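\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\hd}{\mathcal H^2}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Stability of fully localized water waves]{Small fully localized water waves are unique and stable minimizers of the energy}
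\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For three-dimensional water waves with strong surface tension and small prescribed momentum, we prove that the energy has exactly one minimizer, up to translations, among potential flows in arbitrary domains of finite perimeter. The minimizer is a classical solitary wave close to the KP-I lump. It is orbitally stable in the energy norm, with no a priori bound on the perturbed solution.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{capillary--gravity water wave problem} describes the irrotational motion of a layer of ideal fluid under gravity and surface tension. If the fluid fills the region $\Omega=\{(x,y)\in\R^2\times\R:-1<y<\eta(x)\}$ and has velocity $\nabla\vphi$, the motion preserves the energy and the horizontal momentum
\begin{equation}\label{intro}
E=\frac12\int_\Omega|\nabla\vphi|^2+\int_{\R^2}\Bigl(\frac{\eta^2}2+\beta\bigl(\sqrt{1+|\nabla\eta|^2}-1\bigr)\Bigr)dx,
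\qquad I=\int_{\R^2}\eta\,\partial_1\bigl[\vphi(x,\eta(x))\bigr]dx,
\end{equation}
where $\beta>0$ is the Bond number. Solitary waves are the critical points of $E$ at fixed $I$ (see \cite{Ben}), so it is natural to deduce their stability from a minimality property. In two dimensions this was done by Mielke \cite{Mie}, Buffoni \cite{Buf}, and Groves and Wahl\'en \cite{GW}.

In three dimensions, \emph{fully localized} solitary waves, which decay in every horizontal direction, were constructed for $\beta>\frac13$ by Groves and Sun \cite{GS}. Buffoni, Groves, Sun and Wahl\'en \cite{BGSW} obtained such waves by minimizing $E$, at small fixed momentum, over profiles in a small ball of $H^3(\R^2)$, and proved that the set of minimizers is stable. More recently Gui, Lai, Liu, Wei and Yang \cite{GLLWY} proved the orbital stability of a single wave, built by a non-variational method from the lump solution of the KP-I equation.

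All these theorems are \emph{conditional}. They apply only as long as the perturbed surface remains a graph and stays bounded in a norm which the conserved quantities do not control. The restriction is discussed in \cite{HHS,VWW} and is still present in recent work such as \cite{SWZ}. It is needed because $E$ is smooth only in a topology much stronger than the one it defines: a surface of small energy can be steep, overturn, emit drops or enclose bubbles. To our knowledge it has remained open whether fully localized waves are stable without this restriction, and also whether the set of minimizers in \cite{BGSW} consists of the translates of one wave.

We answer both questions. Theorem~\ref{teo:main} states that, for $\beta>\frac13$ and small $\mu>0$, the energy has a unique minimizer with $I=\mu$, up to translations, among potential flows in all domains of locally finite perimeter. The minimizer is a classical solitary wave. Every evolution which starts near it, preserves the momentum and does not increase the energy satisfies
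\[
\sup_t\,\dist(t)\le C\dist(0),
\]
where $\dist$ is the energy distance from the translates of the wave. We do not prove that solutions exist for all times. The estimate holds on the whole interval of existence, whatever the size of the higher norms and the topology of the fluid.

The method comes from the work of Bonacini and Morini \cite{BM} on the Mumford--Shah functional. There a critical point with positive second variation is shown to minimize in a weak topology, by exchanging each competitor for the solution of a penalized problem, which is regular enough for the second variation to be used. Related arguments appear in \cite{FM,CL,AFM}. Our argument has two parts.

In the first part we prove the analogous criterion for solitary waves of any amplitude and any Bond number (Theorem~\ref{teo:crit}). Minimizing over the velocity reduces the energy to
\[
J_\mu(\Omega)=K(\Omega)+\frac{\mu^2}{2m(\Omega)},
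\]
where $K$ is the potential energy and $m$ is the added mass of the domain. Given a rough domain $\Omega$ with height function $\zeta_\Omega$, we solve a problem of the type
\begin{equation}\label{intro2}
\min_{\Omega'}\bigl\{K(\Omega')+r\|\zeta_{\Omega'}-\zeta_\Omega\|_{H^{-2}}\bigr\}.
\end{equation}
Since the penalty is a norm of negative order and is not squared, the solution is a graph with a bound in $H^4$. The main difficulty is to show that the exchange loses less added mass than it saves potential energy. This is delicate because a sheet of air of negligible volume can change $m$ substantially. We obtain it from a sharp one-sided expansion of $m$ which holds for all sets of finite perimeter (Proposition~\ref{prop:garding}).

In the second part we take $\mu$ small. The same penalization shows that all minimizers are small graphs. After a rescaling they converge to a ground state of the KP-I equation, as in the transonic limit of \cite{BGS}. That ground state is unique and nondegenerate by the theorems of Liu, Wei and Yang \cite{LWY} and of Liu and Wei \cite{LW}, and we deduce uniqueness and positivity of the second variation. Spectral information on the lump is also the basis of \cite{GLLWY}.

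Our method relies on the absence of vorticity, and we leave rotational perturbations aside.

\smallskip
Section~\ref{sect:prelim} contains the notation and the known results that we use, and Section~\ref{sect:setting} the statements. The added mass is studied in Section~\ref{sect:mass} and the penalized problem in Section~\ref{sect:pen}. Theorem~\ref{teo:crit} is proved in Section~\ref{sect:crit}. In Section~\ref{sect:small} we apply it to waves of small momentum and prove Theorem~\ref{teo:main}. Two approximation lemmas are postponed to the Appendix.

\section{Notation and preliminaries}\label{sect:prelim}

A vector of $\R^3=\R^2\times\R$ is written $X=(X_x,X_y)$. We set $\Pi:=\{y>-1\}$ and $S:=\{-1<y<0\}$. The norm of $H^s(\R^2)$ is $\|\cdot\|_s$, and $\ip\cdot\cdot$ denotes $L^2$ products. For sets of finite perimeter we refer to \cite{AFP}.

\subsection{Fluid domains}
Let $\Omega\subset\Pi$ have locally finite perimeter in $\R^3$, let $W:=\Omega\cup\{y\le-1\}$, and let $\nu$ be the outer normal on $\partial^*W$. We call $\Omega$ a \emph{fluid domain} if its \emph{potential energy}
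\[
K(\Omega):=\int_{\Omega\sd S}|y|\,dx\,dy+\beta\int_{\partial^*W}(1-\nu_y)\,d\hd
\]
is finite. Its \emph{height} is $\zeta=\zeta_\Omega(x):=\int(\chi_\Omega-\chi_S)\,dy$. Apply the divergence theorem to $X(x)\tau_j(y)$, where $\tau_j=\min\{1,(j+1-|y|)_+\}$, and let $j\to\infty$. The choice $X_x=0$, $X_y\ge0$ shows that $\partial^*W$ has finite area above bounded sets. Then we obtain
\begin{equation}\label{flux}
\int_{\partial^*W}X\cdot\nu\,d\hd=\int_{\R^2}(X_y+\zeta\dv X_x)\,dx\qquad\text{for }X\in C^1_c(\R^2;\R^3).
\end{equation}
In particular the second term of $K$ is $\beta$ times the excess of area over the flat surface. A dry part of the bottom counts as free surface.

Let $\U:=\{\eta\in H^4(\R^2):\inf\eta>-1\}$. For $\eta\in\U$ we set $\Omega_\eta:=\{-1<y<\eta(x)\}$, and we write $K(\eta)$ for $K(\Omega_\eta)$, and likewise for other functionals. Thus $K(\eta)$ is the second integral in the energy \eqref{intro}. Put
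\[
N:=\frac{(-\nabla\eta,1)}{\sqrt{1+|\nabla\eta|^2}},\qquad f_\eta:=K'(\eta)=\eta+\beta\dv N_x .
\]
We compare a fluid domain with $\Omega_\eta$ through the \emph{relative energy} (compare \cite{FH})
\[
R(\Omega|\eta):=\int_{\Omega\sd\Omega_\eta}|y-\eta(x)|\,dx\,dy+\frac\beta2\int_{\partial^*W}|\nu-N|^2\,d\hd .
\]

\begin{lemma}\label{lemma:rel}
Let $L(x)$ be the length of the vertical section of $\Omega\sd\Omega_\eta$ over $x$. Then
\begin{gather}
\|\zeta-\eta\|_0\le\|L\|_0\le2\sqrt{R(\Omega|\eta)},\label{height}\\
K(\Omega)=K(\eta)+\ip{f_\eta}{\zeta-\eta}+R(\Omega|\eta).\label{rel}
\end{gather}
\end{lemma}

\begin{proof}
The integral of $|y-y_0|$ over a set of length $L$ is at least $L^2/4$. This gives \eqref{height}, and for $\eta=0$ it shows that $\zeta\in L^2$. The gravitational terms of $K(\Omega)$ and $K(\eta)$ differ by
\[
\int y(\chi_\Omega-\chi_{\Omega_\eta})=\int_{\Omega\sd\Omega_\eta}|y-\eta|+\ip\eta{\zeta-\eta}.
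\]
Now let $X:=N-e_y$. Writing $1=(1-\nu_y)+\nu_y$ and using \eqref{flux}, we see that $|X|^2$ is integrable on $\partial^*W$. So is $X\cdot\nu=X\cdot(\nu-e_y)-\frac12|X|^2$. Hence \eqref{flux} extends to $X$ by a cut-off, and
\[
\int_{\partial^*W}(1-\nu_y)=\int_{\partial^*W}(1-\nu\cdot N)+\int_{\R^2}(X_y+\zeta\dv N_x)\,dx .
\]
Subtracting the same identity for $\Omega_\eta$ gives \eqref{rel}.
\end{proof}

Since $K''$ is bounded in $H^1$, \eqref{rel} implies $R(\Omega_{\eta'}|\eta)\le C\|\eta'-\eta\|_1^2$. For graphs of bounded slope the two sides are comparable.

\subsection{The added mass}
Let $\T$ be the space of Lipschitz functions on $\Pi$ which vanish for large $|x|$, and let $\G(\Omega)$ be the closure of $\{\nabla\vphi:\vphi\in\T\}$ in $L^2(\Omega;\R^3)$. The \emph{added mass} of a fluid domain is
\[
m(\Omega):=\sup_{\vphi\in\T}M_\Omega(\vphi),\qquad M_\Omega(\vphi):=\int_\Omega\bigl(2\partial_1\vphi-|\nabla\vphi|^2\bigr).
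\]
If $m(\Omega)<\infty$, there is a unique $u_\Omega\in\G(\Omega)$ such that $\int_\Omega\partial_1\vphi=\int_\Omega u_\Omega\cdot\nabla\vphi$ for all $\vphi\in\T$, and $m(\Omega)=\int_\Omega|u_\Omega|^2$.

For $\eta\in\U$, the change of variables $\Theta_\eta(x,t):=(x,t+(1+t)\eta(x))$ gives
\begin{equation}\label{flat}
m(\eta)=\max_{U\in\G(S)}\bigl(2\ip{b_\eta}U-\ip{A_\eta U}U\bigr),
\end{equation}
where
\[
b_\eta:=\bigl(\eta,0,-(1+t)\partial_1\eta\bigr),\qquad
A_\eta:=\begin{pmatrix}(1+\eta)\,\mathrm{Id}&-(1+t)\nabla\eta\\[2pt]-(1+t)\nabla\eta^T&\dfrac{1+(1+t)^2|\nabla\eta|^2}{1+\eta}\end{pmatrix}.
\]
The maximizer $U_\eta=\nabla\tilde\Phi$ solves $P(A_\eta U_\eta)=Pb_\eta$, where $P$ is the orthogonal projection onto $\G(S)$. We extend $\tilde\Phi$ by $3\tilde\Phi(x,-t)-2\tilde\Phi(x,-2t)$ for $0<t\le\frac12$, and independently of $t$ for $t>\frac12$. On $\Pi$ we then define
\[
\Phi_\eta:=\tilde\Phi\circ\Theta_\eta^{-1},\qquad V_\eta:=e_1-\nabla\Phi_\eta,\qquad q_\eta(x):=1-|V_\eta(x,\eta(x))|^2 .
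\]
Thus $u_{\Omega_\eta}=\nabla\Phi_\eta$, and $\int_{\Omega_\eta}V_\eta\cdot\nabla\vphi=0$ for $\vphi\in\T$.

Fix a reference profile $\eta_*\in\U$. We denote by $\B$ a sufficiently small ball of $H^4$ centered at $\eta_*$. Unless stated otherwise, constants depend only on $\beta$ and $\eta_*$.

\begin{lemma}\label{lemma:smooth}
The functionals $K$ and $m$ are smooth on $\B$, with bounded derivatives up to the third order. The map $\eta\mapsto f_\eta$ is a bi-Lipschitz diffeomorphism of $\B$ onto an open subset of $H^2$. For $\eta,\eta'\in\B$,
\begin{gather}
\|U_\eta-U_{\eta'}\|_{H^j(S)}\le C\|\eta-\eta'\|_{j+1}\qquad(j=2,3),\label{lipU}\\
\|q_\eta-q_{\eta'}\|_2^2\le C\|\eta-\eta'\|_3\|\eta-\eta'\|_4 .\label{lipq}
\end{gather}
\end{lemma}

\begin{proof}
The spaces $H^2(S)$ and $H^3(S)$ are algebras, and $A_\eta-\mathrm{Id}\in H^3(S)$ depends smoothly on $\eta$. By elliptic regularity for the Neumann problem in a strip (see \cite[Chapter~2]{Lan}), the solution $U\in\G(S)$ of $P(A_\eta U)=PF$ satisfies $\|U\|_{H^j}\le C\|F\|_{H^j}$ for $j=2,3$. Indeed, one differentiates in $x$ and recovers the $t$-derivatives from the equation. This gives the smoothness of $U_\eta$ and $m$. Taking $U=U_\eta-U_{\eta'}$ and $F=b_{\eta-\eta'}-(A_\eta-A_{\eta'})U_{\eta'}$ gives \eqref{lipU}. The function $(1-|V_\eta|^2)\circ\Theta_\eta$ obeys the same estimates, so \eqref{lipq} follows from the trace inequality $\|F(\cdot,0)\|_2^2\le C\|F\|_{H^2(S)}\|F\|_{H^3(S)}$. Finally, the derivative of $\eta\mapsto f_\eta$ is a coercive elliptic operator in divergence form and an isomorphism from $H^4$ to $H^2$, so the inverse function theorem applies.
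\end{proof}

Choose $d_0>0$ with $1+\eta\ge2d_0$ for all $\eta\in\B$. Since $H^3(S)\subset W^{1,\infty}(S)$, the field $V_\eta$ is bounded in $\Pi$ and Lipschitz in $\{y<\eta+d_0\}$, uniformly for $\eta\in\B$. Hence
\begin{equation}\label{qlip}
\bigl|1-|V_\eta(x,y)|^2-q_\eta(x)\bigr|\le C|y-\eta(x)|\qquad\text{in }\Pi .
\end{equation}
The function $\operatorname{ess\,sup}_y|\nabla\Phi_\eta(\cdot,y)|$ belongs to $L^2\cap L^\infty(\R^2)$. By \eqref{height}, $\nabla\Phi_\eta\in L^2(\Omega)$ for every fluid domain $\Omega$.

Take logarithmic cut-offs $\rho_j(x)$, equal to $1$ for $|x|\le j$, with $j\nabla\rho_j\to0$ in $L^2\cap L^\infty(\R^2)$. Let $\psi_j\in\T$ be the product of $\rho_j$ and the truncation of $\Phi_\eta$ at the levels $\pm j$. Then
\begin{equation}\label{approx}
|\nabla\psi_j-\nabla\Phi_\eta|\le g_j(x),\qquad\text{with $g_j$ bounded in $L^\infty$ and $g_j\to0$ in $L^2(\R^2)$.}
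\end{equation}

\subsection{The KP-I lump}
Let $\beta>\frac13$ and $s_0(\xi):=(\beta-\frac13)\xi_1^2+\xi_2^2/\xi_1^2$. Let $Y$ be the space of real functions on $\R^2$ with $\int(1+s_0)|\hat v|^2<\infty$. It embeds in $H^{1/2}(\R^2)$, and hence in $L^3$. Put
\[
E_0(v):=\frac12\int s_0|\hat v|^2+\frac12\int v^3 .
\]
For $\lambda>0$ the \emph{lump}
\[
Q_\lambda(x):=-2\lambda\,\bar Q\Bigl(\frac{\sqrt\lambda\,x_1}{\sqrt{\beta-1/3}},\frac{\lambda x_2}{\sqrt{\beta-1/3}}\Bigr),\qquad \bar Q(x):=\frac{4(3-x_1^2+x_2^2)}{(3+|x|^2)^2},
\]
solves $(\lambda+s_0(D))Q_\lambda+\frac32Q_\lambda^2=0$, and $\|Q_\lambda\|_0^2$ is proportional to $\sqrt\lambda$. We fix $\lambda$ so that $Q:=Q_\lambda$ has $\|Q\|_0=1$. In this normalization, the results we need read as follows.

\begin{theorem}\label{teo:kp}
\textup{(i)} The minimum of $E_0$ on $\{v\in Y:\|v\|_0=1\}$ is negative and is attained exactly at the translates of $Q$. Minimizing sequences are relatively compact in $Y$ up to translations.

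\textup{(ii)} Every $v\in Y$ with $(\lambda+s_0(D)+3Q)v=0$ is a linear combination of $\partial_1Q$ and $\partial_2Q$.
\end{theorem}

De Bouard and Saut \cite{dBS1,dBS2} proved the compactness in (i) and identified the minimizers with the ground states (see also \cite{BGS}). Liu, Wei and Yang \cite{LWY} proved that the ground states are lumps. Part (ii) is proved in \cite{LW} for smooth solutions that vanish at infinity. This covers solutions in $Y$: since $\lambda+s_0(\xi)\ge(1+|\xi|)/C$, they belong to every $H^s$.

\section{Setting and main results}\label{sect:setting}

\begin{definition}
A \emph{state} is a pair $(\Omega,u)$, where $\Omega$ is a fluid domain with $m(\Omega)<\infty$ and $u\in\G(\Omega)$. Its energy and momentum are
\[
E(\Omega,u):=\frac12\int_\Omega|u|^2+K(\Omega),\qquad I(\Omega,u):=\int_\Omega u_\Omega\cdot u .
\]
\end{definition}

\begin{remark}
By Proposition~\ref{prop:garding}, the condition $m(\Omega)<\infty$ is automatic when $K(\Omega)$ or $R(\Omega|\eta_*)$ is small. If $\Omega$ is open with locally Lipschitz boundary, the truncation used for \eqref{approx} shows that $\G(\Omega)$ contains every square integrable gradient. For $\vphi\in\T$ we have $I(\Omega,\nabla\vphi)=\int_\Omega\partial_1\vphi$. Hence $I$ is the usual impulse, and on graphs $E$ and $I$ agree with \eqref{intro}.
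\end{remark}

As in \cite{Buf}, for $\mu>0$ we introduce $J_\mu(\Omega):=K(\Omega)+\mu^2/(2m(\Omega))$. If $m(\Omega)>0$ and $c_\Omega:=\mu/m(\Omega)$, every state satisfies
\begin{equation}\label{reduce}
E(\Omega,u)-c_\Omega\bigl(I(\Omega,u)-\mu\bigr)=J_\mu(\Omega)+\frac12\int_\Omega|u-c_\Omega u_\Omega|^2 .
\end{equation}

\begin{definition}
A \emph{solitary wave} is a pair $(\eta_*,c)$ with $0\ne\eta_*\in\U$, $c>0$ and
\begin{equation}\label{bern}
f_{\eta_*}=\frac{c^2}2\,q_{\eta_*}.
\end{equation}
Its state is $(\Omega_{\eta_*},c\nabla\Phi_{\eta_*})$, with momentum $\mu=c\,m(\eta_*)$ and energy $E_*=J_\mu(\eta_*)$.
\end{definition}

Equation \eqref{bern} is Bernoulli's law in the moving frame. Thus the state, translated with velocity $ce_1$, is a classical solution of the water wave problem. We shall see in Corollary~\ref{cor:two} that $m'(\eta)=q_\eta$, so \eqref{bern} is equivalent to $J_\mu'(\eta_*)=0$.

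\begin{definition}
A solitary wave is \emph{strictly stable} if there are $C_1>0$ and $\chi_1,\chi_2\in H^2(\R^2)$, with $\det\ip{\chi_i}{\partial_j\eta_*}\ne0$, such that
\begin{equation}\label{stable}
J_\mu''(\eta_*)[h,h]\ge\frac1{C_1}\|h\|_1^2-C_1\sum_{i=1}^2\ip h{\chi_i}^2\qquad\text{for all }h\in H^4(\R^2).
\end{equation}
\end{definition}

The distance of a state from the translates of a solitary wave is defined by
\[
\dist(\Omega,u)^2:=\inf_{\tau\in\R^2}\Bigl\{R\bigl(\Omega|\eta_*(\cdot-\tau)\bigr)+\int_\Omega\bigl|u-c\nabla\Phi_{\eta_*(\cdot-\tau)}\bigr|^2\Bigr\}.
\]

\begin{theorem}\label{teo:main}
Let $\beta>\frac13$. There is $\mu_0>0$ such that for every $\mu\in(0,\mu_0)$ there exists a strictly stable solitary wave $(\eta_\mu,c_\mu)$ of momentum $\mu$ with the following properties.
\begin{enumerate}
\item[(i)] Its translates are the only minimizers of $E$ among all states with $I=\mu$.
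\item[(ii)] There are $\delta,C>0$, depending on $\beta$ and $\mu$, such that the following holds. Let $(\Omega_t,u_t)_{0\le t<T}$, with $T\le\infty$, be any family of states satisfying
\[
E(\Omega_t,u_t)\le E(\Omega_0,u_0),\qquad I(\Omega_t,u_t)=I(\Omega_0,u_0),\qquad\dist(\Omega_0,u_0)<\delta .
\]
Then $\dist(\Omega_t,u_t)\le C\dist(\Omega_0,u_0)$ for all $t\in[0,T)$.
\item[(iii)] As $\mu\to0$ we have $\|\eta_\mu\|_4^2=O(\mu)$, $(1-c_\mu^2)/\mu^2\to\lambda$, and $\mu^{-2}\eta_\mu(x_1/\mu,x_2/\mu^2)\to Q$ in $L^2(\R^2)$.
\end{enumerate}
\end{theorem}

For small $\mu$ the profile $\eta_\mu$ lies in the ball used in \cite{BGSW}. Hence the set of minimizers found there consists of the translates of this wave. The stability estimate follows from a general criterion.

\begin{theorem}\label{teo:crit}
Let $\beta>0$ and let $(\eta_*,c)$ be a strictly stable solitary wave. There are $\delta,C_0,C>0$ such that the functional
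\[
\mathcal L:=E-E_*-c(I-\mu)+C_0(I-\mu)^2
\]
has the following properties.
\begin{enumerate}
\item[(i)] If $R(\Omega|\eta_*(\cdot-\tau))<\delta$ for some $\tau$, then $\dist(\Omega,u)^2\le C\mathcal L(\Omega,u)$.
\item[(ii)] If $\dist(\Omega,u)^2<\delta$, then $\mathcal L(\Omega,u)+|E-E_*|^2+|I-\mu|^2\le C\dist(\Omega,u)^2$.
\end{enumerate}
\end{theorem}

\begin{remark}
In particular, a strictly stable wave of any amplitude is an isolated local minimizer at fixed momentum, up to translations. It also satisfies the estimate of Theorem~\ref{teo:main}(ii) for all families along which $\dist$ is continuous in $t$.
\end{remark}

\section{Expansion of the added mass}\label{sect:mass}

The next estimate shows that, beyond the first variation, roughness adds to $m$ only an arbitrarily small fraction of the relative energy, up to a term of negative order.

\begin{proposition}\label{prop:garding}
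For every $\theta>0$ there are $\kappa,C_\theta>0$ with the following property. If $\eta\in\B$ and $R:=R(\Omega|\eta)\le\kappa$, then $m(\Omega)<\infty$ and
\begin{equation}\label{garding}
m(\Omega)+\frac12\int_\Omega|u_\Omega-\nabla\Phi_\eta|^2\le m(\eta)+\ip{q_\eta}{\zeta-\eta}+\theta R+C_\theta\|\zeta-\eta\|_{-2}^2 .
\end{equation}
\end{proposition}

\begin{proof}
We omit the index $\eta$ from $\Phi$, $V$ and $q$. Fix $\vphi\in\T$, and set $z:=\vphi-\Phi$ and $Z:=\|\nabla z\|_{L^2(\Omega)}$. Expanding the square gives
\begin{equation}\label{g1}
M_\Omega(\vphi)+Z^2=\int_\Omega\bigl(|\nabla\Phi|^2+2V\cdot\nabla\vphi\bigr).
\end{equation}

\smallskip\noindent
{\it Step 1. Passage to a Lipschitz graph.}
Let $\gamma=\eta+\tilde w$ be given by Lemma~\ref{lemma:lip}. We apply Lemma~\ref{lemma:holes} to the set $\Omega_\gamma\setminus\Omega$ and the function $z$, after flattening $\Omega_\gamma$ by the bi-Lipschitz map $\Theta_\gamma$. This yields a set $\omega$ and a Lipschitz function $v$ on $\Omega_\gamma$ such that $v-z$ is bounded and
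\[
|\omega|\le CR^{3/2},\qquad v=z\ \text{ in }\Omega_\gamma\setminus\omega,\qquad\|\nabla v\|_{L^2(\Omega_\gamma)}\le CZ .
\]
The function $\vphi':=\Phi+v=\vphi+(v-z)$ is Lipschitz and belongs to $W^{1,1}(\Omega_\gamma)$. The set $\omega\cup(\Omega\sd\Omega_\gamma)$ has measure at most $CR^{3/2}$, and outside it $\chi_\Omega\nabla\vphi=\chi_{\Omega_\gamma}\nabla\vphi'$ almost everywhere. Moreover $|\nabla\vphi|\le C+|\nabla z|$ and $|\nabla\vphi'|\le C+|\nabla v|$. Therefore \eqref{g1} gives
\begin{equation}\label{g2}
M_\Omega(\vphi)+Z^2\le\int_{\Omega_\gamma}\bigl(|\nabla\Phi|^2+2V\cdot\nabla\vphi'\bigr)+CR^{3/2}+CR^{3/4}Z .
\end{equation}

\smallskip\noindent
{\it Step 2. A divergence-free field in $\Omega_\gamma$.}
Fix $\delta\in(0,\min\{1,d_0\})$ and take $\kappa$ so small that $\|\tilde w\|_\infty\le\delta/2$. The map
\[
\Xi(x,y):=\Bigl(x,\;y+\tilde w(x)\bigl(1+\tfrac{y-\eta(x)}\delta\bigr)_+\Bigr)
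\]
is bi-Lipschitz from $\Omega_\eta$ onto $\Omega_\gamma$, with Jacobian between $\frac12$ and $\frac32$. Define a bounded field $X$ on $\Omega_\gamma$ by $X\circ\Xi:=(D\Xi\,V)/\det D\Xi$. By a change of variables, $\int_{\Omega_\gamma}X\cdot\nabla\psi=0$ for $\psi\in\T$. By a cut-off the same holds for $\psi=\vphi'$.

The map $\Xi$ is the identity outside a layer of thickness $\delta$. Inside the layer $|D\Xi-\mathrm{Id}|\le|\nabla\tilde w|+C|\tilde w|/\delta$ and $|V\circ\Xi-V|\le C|\tilde w|$. Hence
\begin{equation}\label{g3}
\|V-X\|_{L^2(\Omega_\gamma)}^2\le C\delta\|\tilde w\|_1^2+C\delta^{-1}\|\tilde w\|_0^2 .
\end{equation}
For $\psi\in\T$ we have
\[
\int_{\Omega_\gamma}(V-X)\cdot\nabla\psi=\int(\chi_{\Omega_\gamma}-\chi_{\Omega_\eta})\,V\cdot\nabla\psi,
\]
and by \eqref{approx} this remains true for $\psi=\Phi$. Recall that $m(\eta)=\int_{\Omega_\eta}|\nabla\Phi|^2$, and note that $|\nabla\Phi|^2+2V\cdot\nabla\Phi=1-|V|^2$. Replacing $V\cdot\nabla\vphi'$ by $(V-X)\cdot(\nabla\Phi+\nabla v)$, we find that the integral in \eqref{g2} equals
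\[
m(\eta)+\int(\chi_{\Omega_\gamma}-\chi_{\Omega_\eta})(1-|V|^2)+2\int_{\Omega_\gamma}(V-X)\cdot\nabla v .
\]
By \eqref{qlip}, \eqref{g3} and Young's inequality,
\begin{equation}\label{g4}
M_\Omega(\vphi)+\tfrac12Z^2\le m(\eta)+\ip q{\tilde w}+C\delta\|\tilde w\|_1^2+C\delta^{-1}\|\tilde w\|_0^2+CR^{3/2}.
\end{equation}

\smallskip\noindent
{\it Step 3. Conclusion.}
Let $w:=\zeta-\eta$. Then $\|\tilde w-w\|_{L^1}\le|\Omega\sd\Omega_\gamma|\le CR^{3/2}$. Since $q$ is bounded and $L^1(\R^2)\subset H^{-2}$,
\[
|\ip q{\tilde w-w}|+\|\tilde w-w\|_{-2}\le CR^{3/2}.
\]
We also have $\|\tilde w\|_0^2\le\delta^2\|\tilde w\|_1^2+C_\delta\|\tilde w\|_{-2}^2$ and $\|\tilde w\|_1^2\le CR$. So the right-hand side of \eqref{g4} is at most
\[
m(\eta)+\ip qw+\bigl(C\delta+C_\delta\sqrt R\bigr)R+C_\delta\|w\|_{-2}^2 .
\]
We choose first $\delta$ and then $\kappa$ so that the factor in front of $R$ is at most $\theta$. The bound does not depend on $\vphi$, so $m(\Omega)<\infty$. Letting $\nabla\vphi\to u_\Omega$ gives \eqref{garding}.
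\end{proof}

\begin{corollary}\label{cor:two}
If $\eta\in\B$ and $R=R(\Omega|\eta)$ is small enough, then
\[
\bigl|m(\Omega)-m(\eta)-\ip{q_\eta}{\zeta-\eta}\bigr|+\int_\Omega|u_\Omega-\nabla\Phi_\eta|^2\le CR .
\]
In particular $m'(\eta)=q_\eta$.
\end{corollary}

\begin{proof}
By \eqref{approx}, \eqref{height} and \eqref{qlip},
\[
m(\Omega)\ge\lim_jM_\Omega(\psi_j)=m(\eta)+\int(\chi_\Omega-\chi_{\Omega_\eta})(1-|V_\eta|^2)\ge m(\eta)+\ip{q_\eta}{\zeta-\eta}-CR .
\]
We combine this with \eqref{garding} for $\theta=1$ and with \eqref{height}.
\end{proof}

\section{The penalized problem}\label{sect:pen}

We now exchange a rough domain for a smooth one. We write $f_*:=f_{\eta_*}$ and $q_*:=q_{\eta_*}$. The profile $\eta_*$ need not be a solitary wave here.

\begin{proposition}\label{prop:pen}
For every $\theta\in(0,1)$ there are $\kappa,C_\theta>0$ with the following property. If $R_*:=R(\Omega|\eta_*)\le\kappa$, then there exist $\eta\in\B$ and $g\ge R(\Omega|\eta)$ such that, with $w:=\zeta_\Omega-\eta$,
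\begin{gather}
K(\Omega)=K(\eta)+\ip{f_*}w+g,\qquad R_*=R(\Omega_\eta|\eta_*)+g,\label{p1}\\
m(\Omega)\le m(\eta)+\ip{q_*}w+\theta g,\label{p2}\\
\|\eta-\eta_*\|_4^2\le C_\theta R_*,\qquad\sqrt{R_*}\,\|w\|_{-2}\le\theta g .\label{p3}
\end{gather}
\end{proposition}

\begin{proof}
We may assume $R_*>0$. Put $r:=\Lambda\sqrt{R_*}$, where $\Lambda\ge1/\theta$ will be chosen large. Afterwards $\kappa$ is chosen small, so that $r$ is small. We solve
\begin{equation}\label{pen}
\min_{\Omega'}\bigl\{K(\Omega')-\ip{f_*}{\zeta_{\Omega'}}+r\|\zeta_{\Omega'}-\zeta\|_{-2}\bigr\}
\end{equation}
by duality. By Lemma~\ref{lemma:smooth}, for $\|f-f_*\|_2\le r$ there is $\eta^f\in\B$ with $K'(\eta^f)=f$ and $\|\eta^f-\eta_*\|_4\le Cr$. By \eqref{rel},
\[
D(f):=K(\eta^f)+\ip f{\zeta-\eta^f}=\min_{\eta'\in\U}\bigl\{K(\eta')+\ip f{\zeta-\eta'}\bigr\}.
\]
Thus $D$ is concave and of class $C^1$, with $D'(f)=\zeta-\eta^f$. It attains its maximum on the closed ball $\{\|f-f_*\|_2\le r\}$ at some $f$. Let $\eta:=\eta^f$. The first order condition at $f$ is
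\[
\ip{f-f_*}w=r\|w\|_{-2}.
\]
Together with \eqref{rel}, this shows that $\Omega_\eta$ solves \eqref{pen}. It also gives \eqref{p1} and \eqref{p3} with
\[
g:=R(\Omega|\eta)+r\|w\|_{-2}.
\]

It remains to prove \eqref{p2}. By \eqref{p1} and \eqref{height} we have $R(\Omega|\eta)\le R_*$, and both $\|w\|_0$ and $\|\eta-\eta_*\|_0$ are at most $2r/\Lambda$. Interpolation gives $\|\eta-\eta_*\|_3\le C\Lambda^{-1/4}r$, so that $\|q_\eta-q_*\|_2\le C\Lambda^{-1/8}r$ by \eqref{lipq}. Let $C'_\theta$ be the constant in \eqref{garding}. Then
\[
m(\Omega)\le m(\eta)+\ip{q_*}w+\theta R(\Omega|\eta)+\bigl(C\Lambda^{-1/8}+2C'_\theta\Lambda^{-1}\bigr)\,r\|w\|_{-2},
\]
and \eqref{p2} follows for $\Lambda$ large.
\end{proof}

\section{Proof of Theorem~\ref{teo:crit}}\label{sect:crit}

\noindent
{\it Step 1. Choice of the translation.}
To prove (i) we may suppose that $R(\Omega|\eta_*)<\delta$. By \eqref{height} and the implicit function theorem, there is $\tau$ with $|\tau|\le C\sqrt\delta$ such that $\ip{\zeta(\cdot+\tau)-\eta_*}{\chi_i}=0$ for $i=1,2$. We translate $\Omega$ by $-\tau$. This does not change $K(\Omega)$, so \eqref{rel} shows that now $R_*:=R(\Omega|\eta_*)\le C\sqrt\delta$. Moreover $\ip{\zeta-\eta_*}{\chi_i}=0$.

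\smallskip\noindent
{\it Step 2. The reduced energy.}
We claim that, for $\delta$ small,
\begin{equation}\label{c1}
J_\mu(\Omega)-J_\mu(\eta_*)\ge R_*/C .
\end{equation}
Apply Proposition~\ref{prop:pen}, and set $h:=\eta-\eta_*$ and $c_\eta:=\mu/m(\eta)$. Below $C$ does not depend on $\theta$, and $\delta$ is small depending on $\theta$. We have $\|h\|_0\le2\sqrt{R_*}$ and $\|h\|_4^2\le C_\theta R_*$. Hence $|m(\eta)-m(\eta_*)|\le|\ip{q_*}h|+C\|h\|_4^2\le C\sqrt{R_*}$, and so $|c_\eta-c|\le C\sqrt{R_*}$.

By the convexity of $m\mapsto\mu^2/(2m)$, \eqref{bern} and \eqref{p1}--\eqref{p3},
\begin{align*}
J_\mu(\Omega)&\ge J_\mu(\eta)+\ip{f_*}w+g-\frac{c_\eta^2}2\bigl(\ip{q_*}w+\theta g\bigr)\\
&\ge J_\mu(\eta)+(1-C\theta)g-C|c_\eta-c|\,\|w\|_{-2}\;\ge\;J_\mu(\eta)+(1-C\theta)g .
\end{align*}
By Step 1, $\ip h{\chi_i}^2=\ip w{\chi_i}^2\le C\|w\|_{-2}^2\le C\theta g$. Since $J'_\mu(\eta_*)=0$, Taylor's formula in $H^4$ and \eqref{stable} give
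\[
J_\mu(\eta)-J_\mu(\eta_*)\ge\frac1{2C_1}\|h\|_1^2-C\theta g-C(C_\theta R_*)^{3/2}.
\]
Finally $R_*\le g+C\|h\|_1^2$ by \eqref{p1}. Choosing first $\theta$ and then $\delta$ small, we obtain \eqref{c1}.

\smallskip\noindent
{\it Step 3. The velocity.}
In this step and the next, $\|\cdot\|$ is the norm of $L^2(\Omega)$. Corollary~\ref{cor:two} gives
\[
|c_\Omega-c|+\|c_\Omega u_\Omega-c\nabla\Phi_{\eta_*}\|\le C\sqrt{R_*}.
\]
By \eqref{reduce} and \eqref{c1},
\[
E-E_*-c(I-\mu)\ge R_*/C+\tfrac12\|u-c_\Omega u_\Omega\|^2-C\sqrt{R_*}\,|I-\mu| .
\]
Young's inequality now gives (i) for $C_0$ large.

\smallskip\noindent
{\it Step 4. Proof of \textup{(ii)}.}
Translate $\Omega$ so that $D:=R(\Omega|\eta_*)+\|u-c\nabla\Phi_{\eta_*}\|^2<\delta$. By Corollary~\ref{cor:two}, $\|u-cu_\Omega\|^2\le CD$. We have the identities
\begin{align*}
I-\mu&=\ip{u_\Omega}{u-cu_\Omega}+c\bigl(m(\Omega)-m(\eta_*)\bigr),\\
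E-E_*-c(I-\mu)&=K(\Omega)-K(\eta_*)-\frac{c^2}2\bigl(m(\Omega)-m(\eta_*)\bigr)+\frac12\|u-cu_\Omega\|^2 .
\end{align*}
The first expression is $O(\sqrt D)$. The second is $O(D)$ by \eqref{rel} and Corollary~\ref{cor:two}, because the linear terms cancel by \eqref{bern}. We conclude by taking the infimum over translations. \qed

\section{Application to waves of small momentum}\label{sect:small}

In this section $\beta>\frac13$, and we write $\e:=\mu$ when the momentum serves as a length scale. The symbols $O$, $o$ and $\lesssim$ refer to $\e\to0$ and are uniform in the functions involved. We use Sections~\ref{sect:prelim} and~\ref{sect:pen} with $\eta_*=0$, so that $R_*=K(\Omega)$ and $f_*=q_*=0$. Let $e(\mu)$ be the infimum of $J_\mu$ over all fluid domains. We shall often use the identity
\begin{equation}\label{Jid}
J_\mu=\mu+\frac{2K-m}2+\frac{(m-\mu)^2}{2m}.
\end{equation}

\subsection{The long wave expansion}
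Since $\ip{b_h}{\nabla\psi}=\int h\,\partial_1\psi(\cdot,0)$, the Fourier transform gives
\[
m_2(h):=\|Pb_h\|_{L^2(S)}^2=\int\ell|\hat h|^2,\qquad\ell(k):=\frac{k_1^2}{|k|\tanh|k|}.
\]
Put $s(k):=1+\beta|k|^2-\ell(k)$ and $\nn h^2:=\int(\e^2+s)|\hat h|^2$. From $1\le|k|\coth|k|\le1+|k|^2/3$ we see that $s$ is comparable to $|k|^2+k_2^2/|k|^2$, and that $|\ell-1|\lesssim s$. In particular $\e\|h\|_0+\|\nabla h\|_0\lesssim\nn h$. Also $\|b_h-Pb_h\|^2_{L^2(S)}=\int(1+k_1^2/3-\ell)|\hat h|^2$, whence
\begin{equation}\label{Pb}
\|Pb_h-he_1\|_{L^2(S)}\lesssim\nn h .
\end{equation}

We have $s\gtrsim k_1^2+k_2^2/k_1^2$ where $|k_2|\le|k_1|$, and $s\gtrsim1+|k|^2$ elsewhere. Hence $\int(\kappa^2+s)^{-r/2}dk\lesssim\kappa^{3-r}$ for fixed $r>3$ and $0<\kappa\lesssim1$. By the inequalities of Hausdorff--Young and H\"older, with $r=2p/(p-2)$,
\begin{equation}\label{sob}
\|h\|_{L^p}^2\lesssim\kappa^{1-6/p}\int(\kappa^2+s)|\hat h|^2\qquad(p=3,4).
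\end{equation}

Define the rescaled function $h^\natural$ by $h(x)=\e^2h^\natural(\e x_1,\e^2x_2)$, and put
\[
s_\e(\xi):=\e^{-2}s(\e\xi_1,\e^2\xi_2),\qquad|v|_\e^2:=\int(1+s_\e)|\hat v|^2 .
\]
Then $\|h\|_0^2=\e\|h^\natural\|_0^2$, $\nn h^2=\e^3|h^\natural|_\e^2$ and $\int h^3=\e^3\int(h^\natural)^3$. By \eqref{sob}, $\|v\|_{L^4}\lesssim|v|_\e$.

Let $v^\flat$ be the part of $v$ whose frequencies $\xi$ are such that $k=(\e\xi_1,\e^2\xi_2)$ satisfies $|k|\le\sqrt\e$ and $|k_2|\le\sqrt\e|k_1|$. On this set $s_\e=(1+O(\e))s_0$, and outside it $s_\e\gtrsim1/\e$. Therefore, if $|v|_\e\lesssim1$, then
\begin{equation}\label{cut}
v^\flat\text{ is bounded in }Y,\qquad v-v^\flat\to0\text{ in }L^2\cap L^3,\qquad\int s_\e|\hat v|^2\ge\int s_0|\widehat{v^\flat}|^2-o(1).
\end{equation}

\begin{lemma}\label{lemma:exp}
If $\|\eta\|_4^2\lesssim\e$, then $\|U_\eta-\eta e_1\|_{L^2(S)}\lesssim\nn\eta$ and
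\begin{gather}
m(\eta)=m_2(\eta)-\int\eta^3+O(\sqrt\e)\nn\eta^2,\label{e1}\\
2K(\eta)-m(\eta)=\int s|\hat\eta|^2+\int\eta^3+O(\sqrt\e)\nn\eta^2 .\label{e2}
\end{gather}
Moreover $e(\mu)\le\mu+\e^3(E_0(Q)+o(1))$. In particular $e(\mu)<\mu$ for small $\mu$.
\end{lemma}

\begin{proof}
Let $A=A_\eta$ and $Z=Pb_\eta$. We have $|A-\mathrm{Id}|\lesssim|\eta|+|\nabla\eta|\lesssim\sqrt\e$ and $\|\eta\|_{L^4}^2\lesssim\|\eta\|_0\|\nabla\eta\|_0$. With \eqref{Pb}, this shows that $(A-\mathrm{Id})\eta e_1$ and $(A-\mathrm{Id})Z$ are $O(\sqrt\e)\nn\eta$ in $L^2(S)$. So is $U_\eta-Z$, because $P(A(U_\eta-Z))=-P((A-\mathrm{Id})Z)$. This proves the first claim. By \eqref{flat},
\[
m(\eta)=m_2(\eta)-\ip{(A-\mathrm{Id})Z}Z+\ip{A(U_\eta-Z)}{U_\eta-Z}.
\]
Replacing $Z$ by $\eta e_1$ in the middle term and using $A_{11}=1+\eta$, we get \eqref{e1}. Then \eqref{e2} follows from $2K(\eta)=\|\eta\|_0^2+\beta\|\nabla\eta\|_0^2+O(\e)\|\nabla\eta\|_0^2$.

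Now fix $v$ with $\|v\|_0=1$ and $\hat v\in C_c^\infty(\{\xi_1\ne0\})$, and define $\eta$ by $\eta^\natural=v$. Then $m(\eta)=\e+O(\e^3)$, so \eqref{Jid} and \eqref{e2} give $J_\mu(\eta)=\mu+\e^3(E_0(v)+o(1))$. Such functions $v$ approximate $Q$ in $Y$.
\end{proof}

\subsection{Existence of minimizers}
For small graphs the following compactness result is due to \cite{BGSW}. We give a short proof, based on a dilation of the transverse variable, a device familiar from the study of travelling waves for Schr\"odinger equations (see \cite{Mar}).

\begin{proposition}\label{prop:exist}
Let $\mu$ be small. Every minimizer of $J_\mu$ is a graph $\Omega_\eta$ with $\|\eta\|_4^2\lesssim\mu$, and $(\eta,\mu/m(\eta))$ is a solitary wave. If $J_\mu(\Omega_n)\to e(\mu)$, then, up to a subsequence and translations, $R(\Omega_n|\eta)\to0$ for some minimizer $\eta$.
\end{proposition}

\begin{proof}
{\it Step 1. Reduction to graphs.}
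Let $J_\mu(\Omega)\le2\mu$, so that $K(\Omega)\le2\mu$ and $m(\Omega)\ge\mu/4$. Apply Proposition~\ref{prop:pen} with $\theta=\frac1{32}$. Then $\|\eta\|_4^2\lesssim\mu$ and $g=K(\Omega)-K(\eta)\le2\mu$. Moreover $m(\eta)\ge m(\Omega)-\theta g\ge\mu/8$. Therefore $\frac{\mu^2}{2m(\eta)}-\frac{\mu^2}{2m(\Omega)}\le16\theta g$, that is,
\begin{equation}\label{sel}
J_\mu(\eta)+g/2\le J_\mu(\Omega).
\end{equation}
If $\Omega$ is a minimizer, then $g=0$ and $\Omega=\Omega_\eta$. Since $\eta$ is a critical point of $J_\mu$ in $\U$, the first assertion follows. For a minimizing sequence $\Omega_n$ we obtain a minimizing sequence $\eta_n$ with $\|\eta_n\|_4^2\lesssim\mu$ and $g_n\to0$.

\smallskip\noindent
{\it Step 2. Splitting.}
Here $\mu$ is fixed and $n\to\infty$. If $\eta_n\to0$ uniformly along a subsequence, then also $\nabla\eta_n\to0$ uniformly. In that case $2K(\eta_n)-m(\eta_n)=\int s|\hat\eta_n|^2+o(1)$, and \eqref{Jid} contradicts $e(\mu)<\mu$. So, after translations and along a subsequence, $\eta_n\rightharpoonup\eta\ne0$ in $H^4$. Set $r_n:=\eta_n-\eta$, which tends to zero in $C^1_{\rm loc}$. We claim that
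\begin{equation}\label{split}
K(\eta_n)=K(\eta)+K(r_n)+o(1),\qquad m(\eta_n)=m(\eta)+m(r_n)+o(1).
\end{equation}
The first relation holds because $\int(|\eta|+|\nabla\eta|)(|r_n|+|\nabla r_n|)\to0$. For the second, $U_{r_n}$ is bounded in $H^3(S)$, and its equation shows that it tends to zero weakly, hence locally uniformly. Since $\eta$ and $\nabla\eta$ vanish at infinity,
\[
P\bigl(A_{\eta_n}(U_\eta+U_{r_n})-b_{\eta_n}\bigr)=P\bigl((A_{\eta_n}-A_\eta)U_\eta+(A_{\eta_n}-A_{r_n})U_{r_n}\bigr)\to0\quad\text{in }L^2(S).
\]
Thus $U_{\eta_n}-U_\eta-U_{r_n}\to0$ in $L^2(S)$. Now \eqref{split} follows from $m(\eta_n)=\ip{b_\eta+b_{r_n}}{U_{\eta_n}}$.

\smallskip\noindent
{\it Step 3. Compactness.}
For $0\ne h\in\U$ and $a>1$, put $h^a(x):=h(x_1,x_2/a)$. Then $K(h^a)<aK(h)$, because $\partial_2h\ne0$. Dilating the test functions shows that $m(h^a)\ge a\,m(h)$. Taking $a=\mu/\mu'$ we get
\begin{equation}\label{subh}
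J_{\mu'}(h)>\frac{\mu'}\mu\,e(\mu)\qquad\text{for }0<\mu'<\mu .
\end{equation}
We have $m_1:=m(\eta)>0$, since $Pb_\eta\ne0$. Suppose that $m(r_n)\to m'>0$ along a subsequence. Let $\mu_1:=\mu m_1/(m_1+m')$ and $\mu_2:=\mu-\mu_1$. By \eqref{split}, $e(\mu)=J_{\mu_1}(\eta)+\lim J_{\mu_2}(r_n)$, which contradicts \eqref{subh}.

Hence $m(r_n)\to0$ and $e(\mu)=J_\mu(\eta)+\lim K(r_n)$. So $\eta$ is a minimizer and $K(r_n)\to0$. As $g_n\to0$, we obtain $K(\Omega_n)\to K(\eta)$ and $\zeta_{\Omega_n}\to\eta$ in $L^2$. By \eqref{rel}, $R(\Omega_n|\eta)\to0$.
\end{proof}

\subsection{Convergence to the lump}
For a fixed $M>0$ consider the convex set
\[
\mathcal N:=\{\eta\in H^5:\nn\eta+\|\nabla\eta\|_4\le M\e^{3/2}\}.
\]

\begin{lemma}\label{lemma:apriori}
For a suitable $M$ and all small $\mu$, every minimizer of $J_\mu$ belongs to $\mathcal N$.
\end{lemma}

\begin{proof}
Let $\eta$ be a minimizer and $\alpha:=\nn\eta\lesssim\sqrt\e$. Inequality \eqref{sob} with $\kappa=\alpha/\sqrt\e$ gives $\|\eta\|_{L^3}^2\lesssim\sqrt\e\,\alpha$. By \eqref{Jid} we have $2K(\eta)\le m(\eta)$, so \eqref{e2} yields $\alpha^2\lesssim\e^3+\e^{3/4}\alpha^{3/2}$. Hence $\alpha\lesssim\e^{3/2}$.

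The speed satisfies $c=\mu/m(\eta)\le2e(\mu)/\mu\le2$. Let $h:=\eta(\cdot+\tau)-\eta$. Both $\eta$ and its translate solve \eqref{bern}, so Lemma~\ref{lemma:smooth} gives $\|h\|_4^2\lesssim\|h\|_3\|h\|_4$. By interpolation $\|h\|_4\lesssim\|h\|_0$. Dividing by $|\tau|$ and letting $\tau\to0$, we find $\|\nabla\eta\|_4\lesssim\|\nabla\eta\|_0\lesssim\alpha$.
\end{proof}

\begin{lemma}\label{lemma:hess}
For $\eta\in\mathcal N$ and $h\in H^4$,
\begin{gather}
m''(\eta)[h,h]=2m_2(h)-6\int\eta h^2+O(\e^{1/4})\nn h^2,\label{h1}\\
m'(\eta)[h]=2\ip\eta h+O(\e^{3/2})\nn h .\label{h2}
\end{gather}
\end{lemma}

\begin{proof}
Write $A=A_\eta$ and $U=U_\eta$. We first show that
\begin{equation}\label{sup}
\|\eta\|_{W^{1,\infty}}+\|U\|_{L^\infty}\lesssim\e^{5/4}.
\end{equation}
We have $\|\nabla\eta\|_{L^\infty}\lesssim\e^{3/2}$ and, by \eqref{sob}, $\|\eta\|_{L^4}\lesssim\e^{5/4}$. These give the bound for $\eta$. Let $U^\circ:=U-\eta e_1$. By Lemma~\ref{lemma:exp} and \eqref{lipU}, $\|U^\circ\|_{L^2(S)}\lesssim\e^{3/2}$ and $\|U^\circ\|_{H^3(S)}\lesssim\e^{1/2}$. Interpolation in $t$ gives
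\[
\sup_t\|U^\circ(\cdot,t)\|_0\lesssim\|U^\circ\|_{L^2(S)}^{5/6}\|U^\circ\|_{H^3(S)}^{1/6}\lesssim\e^{4/3}.
\]
Applying \eqref{lipU} to the translates of $\eta$ gives $\|\nabla_xU^\circ\|_{L^\infty}\lesssim\e^{3/2}$, and \eqref{sup} follows.

Let $\nn h=1$, so that $\|h\|_1\lesssim1/\e$. Let $A'$ and $A''$ be the derivatives of $A$ in the direction $h$. They satisfy $|A'|^2+|A''|\lesssim h^2+|\nabla h|^2$. Differentiating \eqref{flat} twice,
\[
m''(\eta)[h,h]=2\max_{X\in\G(S)}\bigl(2\ip{b_h-A'U}X-\ip{AX}X\bigr)-\ip{A''U}U .
\]
The last term is $O(\e^{1/2})$ by \eqref{sup}. The maximum exceeds the value at $Z:=Pb_h$ by at most $C\|A'U+(A-\mathrm{Id})Z\|_{L^2}^2=O(\e^{1/2})$. That value is
\[
m_2(h)-2\ip{A'U}Z-\ip{(A-\mathrm{Id})Z}Z .
\]
By \eqref{Pb} and \eqref{sup}, replacing $Z$ by $he_1$ in the last two terms costs $O(\e^{1/4})$. The third term then becomes $\int\eta h^2$. Since $(A'U)_1=hU_1-(1+t)\partial_1h\,U_3$,
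\[
\ip{A'U}{he_1}=\int\eta h^2+O\bigl(\|h\|_{L^4}^2\|U^\circ\|_{L^2}\bigr)+O(\e^{1/4}),
\]
and the first error is $O(\e)$ by \eqref{sob}. This proves \eqref{h1}. To get \eqref{h2}, we polarize \eqref{h1} and integrate along the segment from $0$ to $\eta$. We then use $|\ell-1|\lesssim s$ and $|\int\eta^2h|\lesssim\e^{3/2}\nn h$.
\end{proof}

\begin{lemma}\label{lemma:conv}
Let $\eta$ be a minimizer of $J_\mu$ with speed $c$, translated so that $\|\eta^\natural-Q\|_0$ is as small as possible. Then $\ip{\eta^\natural-Q}{\partial_iQ}=0$ for $i=1,2$. As $\mu\to0$, uniformly over all minimizers,
\[
\eta^\natural\to Q\ \text{ in }L^2\cap L^3,\qquad m(\eta)/\e\to1,\qquad(1-c^2)/\e^2\to\lambda .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:apriori}, $v:=\eta^\natural$ satisfies $|v|_\e\lesssim1$, and $2K(\eta)-m(\eta)=O(\e^3)$ by \eqref{e2}. Then \eqref{Jid} and $e(\mu)<\mu$ give $m(\eta)=\e+O(\e^2)$. Thus $c\to1$, and $\|v\|_0\to1$ by \eqref{e1}. From \eqref{cut}, \eqref{Jid} and Lemma~\ref{lemma:exp},
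\[
E_0(v^\flat)-o(1)\le\frac12\int s_\e|\hat v|^2+\frac12\int v^3\le E_0(Q)+o(1).
\]
Along any sequence $\mu\to0$, the functions $v^\flat/\|v^\flat\|_0$ therefore form a minimizing sequence in Theorem~\ref{teo:kp}(i). It follows that the $L^2$ distance from $v$ to the translates of $Q$ tends to zero. In particular the best translation exists, and the orthogonality is its first order condition. Since $v$ is bounded in $L^4$, we get $v\to Q$ in $L^3$. The last display then gives $\int s_\e|\hat v|^2\to\int s_0|\hat Q|^2$.

By \eqref{h1}, $m'(\eta)[\eta]=2m_2(\eta)-3\int\eta^3+o(\e^3)$. Testing \eqref{bern} with $\eta$ gives
\[
(1-c^2)\,m_2(\eta)=-\int s|\hat\eta|^2-\frac32c^2\int\eta^3+o(\e^3).
\]
Hence $(1-c^2)/\e^2\to-\int s_0|\hat Q|^2-\frac32\int Q^3=\lambda$.
\end{proof}

\begin{lemma}\label{lemma:coer}
For $\e\ge0$ let $B_\e(v):=\int(\lambda+s_\e)|\hat v|^2+3\int Qv^2$. There is $C_2>0$ such that, for small $\e>0$ and all $v\in H^1(\R^2)$,
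\[
B_\e(v)+C_2\Bigl(\ip vQ^2+\sum_i\ip v{\partial_iQ}^2\Bigr)\ge\frac1{C_2}|v|_\e^2 .
\]
\end{lemma}

\begin{proof}
If not, there are $\e_n\to0$ and $v_n$ with $|v_n|_{\e_n}=1$ such that $\limsup B_{\e_n}(v_n)\le0$ and the three products tend to zero. By \eqref{cut} we may assume $v_n^\flat\rightharpoonup v$ in $Y$, and then $v_n\to v$ in $L^2_{\rm loc}$. Since $Q$ vanishes at infinity, $\int Qv_n^2\to\int Qv^2$. Therefore $B_0(v)\le0$, and $v$ is orthogonal to $Q$, $\partial_1Q$ and $\partial_2Q$.

The minimality of $Q$ implies $B_0\ge0$ on $Q^\perp$. So $v$ minimizes $B_0$ on $Q^\perp$, and $\mathcal Mv=aQ$ for some $a\in\R$, where $\mathcal M:=\lambda+s_0(D)+3Q$. The function $\dot Q:=\partial_\lambda Q_\lambda$ belongs to $Y$, and it satisfies $\mathcal M\dot Q=-Q$ and $\ip Q{\dot Q}>0$. From $a\ip Q{\dot Q}=-\ip vQ=0$ we get $a=0$. Theorem~\ref{teo:kp}(ii) now gives $v=0$. But then $\liminf B_{\e_n}(v_n)\ge\min\{\lambda,1\}$, a contradiction.
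\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:main}]
By Proposition~\ref{prop:exist}, minimizers of $J_\mu$ exist. Let $\eta$ and $\tilde\eta$ be two of them, possibly equal, translated as in Lemma~\ref{lemma:conv}. Let $c$ be the speed of $\eta$, and put $F_c:=K-\frac{c^2}2m$.

Let $\bar\eta$ lie on the segment from $\eta$ to $\tilde\eta$. Then $\bar\eta\in\mathcal N$ and $\bar\eta^\natural\to Q$ in $L^2\cap L^3$. Moreover
\[
1+\beta|k|^2-c^2\ell=s+(1-c^2)\ell=s+\lambda\e^2+o(1)(\e^2+s).
\]
Hence Lemma~\ref{lemma:hess} gives, for $h\in H^4$ and $v:=h^\natural$,
\begin{equation}\label{f1}
F_c''(\bar\eta)[h,h]=\e^3\bigl(B_\e(v)+o(1)|v|_\e^2\bigr),\qquad m'(\bar\eta)[h]=2\e\bigl(\ip vQ+o(1)|v|_\e\bigr).
\end{equation}

\smallskip\noindent
{\it Step 1. Strict stability.}
We have
\[
J_\mu''(\eta)[h,h]=F_c''(\eta)[h,h]+\frac{c^2}{m(\eta)}\bigl(m'(\eta)[h]\bigr)^2 .
\]
Since $c^2/m(\eta)\gtrsim1/\e$, for small $\e$ the last term is at least
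\[
2C_2\e^3\bigl(\ip vQ+o(1)|v|_\e\bigr)^2\ge\e^3\bigl(C_2\ip vQ^2-o(1)|v|_\e^2\bigr).
\]
Lemma~\ref{lemma:coer} then yields \eqref{stable} with $\chi_i(x):=(\partial_iQ)(\e x_1,\e^2x_2)$. Up to positive factors on its columns, the matrix $\ip{\chi_i}{\partial_j\eta}$ equals $-\ip{\partial_i\partial_jQ}{\eta^\natural}$. This converges to the invertible matrix $\ip{\partial_iQ}{\partial_jQ}$.

\smallskip\noindent
{\it Step 2. Uniqueness.}
Take $h:=\tilde\eta-\eta$, so that $\ip v{\partial_iQ}=0$. Since $\mu=c\,m(\eta)$,
\[
0=J_\mu(\tilde\eta)-J_\mu(\eta)=F_c(\tilde\eta)-F_c(\eta)+\frac{c^2}{2m(\tilde\eta)}\bigl(m(\tilde\eta)-m(\eta)\bigr)^2 .
\]
We use $F_c'(\eta)=0$ and integrate \eqref{f1} along the segment. As in Step 1, the right-hand side is at least
\[
\frac{\e^3}2\bigl(B_\e(v)+C_2\ip vQ^2-o(1)|v|_\e^2\bigr).
\]
By Lemma~\ref{lemma:coer}, $v=0$ for small $\mu$. We set $\eta_\mu:=\eta$ and $c_\mu:=c$. Then (i) follows from \eqref{reduce}, and (iii) from Proposition~\ref{prop:exist} and Lemma~\ref{lemma:conv}.

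\smallskip\noindent
{\it Step 3. Stability.}
Fix $\mu$, and apply Theorem~\ref{teo:crit} with $\eta_*=\eta_\mu$. By part (ii) of that theorem, the energy $E^0$ and the momentum $I^0$ of the initial state satisfy $|E^0-e(\mu)|+|I^0-\mu|\le C\delta$. Every state has $E\ge K+I^2/(2m)$. Hence, for all $t$,
\[
J_\mu(\Omega_t)\le\max\{1,(\mu/I^0)^2\}\,E^0\le e(\mu)+C\delta .
\]
By Proposition~\ref{prop:exist} and Step 2, for $\delta$ small each $\Omega_t$ satisfies the hypothesis of Theorem~\ref{teo:crit}(i). Therefore
\[
\dist(\Omega_t,u_t)^2\le C\mathcal L(\Omega_t,u_t)\le C\mathcal L(\Omega_0,u_0)\le C^2\dist(\Omega_0,u_0)^2 .\qedhere
\]
\end{proof}

\section{Appendix}

Here we prove the two lemmas used in Proposition~\ref{prop:garding}. We write $\mathsf M$ for the Hardy--Littlewood maximal operator. The first lemma is a version of the classical Lipschitz approximation of sets with small excess. No minimality is assumed.

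\begin{lemma}\label{lemma:lip}
Let $\eta\in\B$ and let $R=R(\Omega|\eta)$ be small. There is a function $\tilde w$ on $\R^2$ with
\[
\operatorname{Lip}\tilde w\le C,\qquad\|\tilde w\|_1^2\le CR,\qquad\|\tilde w\|_\infty\le CR^{1/4},
\]
such that $\gamma:=\eta+\tilde w$ satisfies $\hd(\partial^*W\cap\Omega_\gamma)\le CR$ and $|\Omega\sd\Omega_\gamma|\le CR^{3/2}$.
\end{lemma}

\begin{proof}
Let $w:=\zeta-\eta$. Let $\alpha$ and $\sigma$ be the projections on $\R^2$ of the measures $\hd$ and $|\nu-N|^2\hd$ on $\partial^*W$. Then $\sigma(\R^2)\le CR$. By \eqref{flux}, $\nu_y\hd$ projects to $dx$, and $-(\nu_x+\nu_y\nabla\eta)\hd$ projects to $Dw$. Since $N_y$ is bounded below, there are constants such that $1\le C\nu_y+C'|\nu-N|^2$. Also $|\nu_x+\nu_y\nabla\eta|\le C|\nu-N|$. Consequently, for every Borel set $B$,
\begin{equation}\label{a1}
\alpha(B)\le C\bigl(|B|+\sigma(B)\bigr),\qquad|Dw|(B)^2\le C\sigma(B)\bigl(|B|+\sigma(B)\bigr).
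\end{equation}

Let $G$ be the set of Lebesgue points of $w$ at which $\mathsf M(\sigma+w^2dx)\le1$. Then $|\R^2\setminus G|\le CR$. On $G$ we have $|w|\le1$ and $\mathsf M|Dw|\le C$, so $w|_G$ is Lipschitz (see \cite[Theorem~5.34]{AFP}). Let $\tilde w$ be an extension with the same bounds. Almost everywhere in $G$, $\nabla\tilde w$ is the density of $Dw$. Differentiating \eqref{a1} therefore gives $|\nabla\tilde w|^2\le C\,d\sigma/dx$ there. Thus $\|\tilde w\|_1^2\le CR$. The Lipschitz bound gives $\|\tilde w\|_\infty^4\le C\|\tilde w\|_0^2\le CR$.

We now use Vol'pert's slicing theorem (see \cite{CCF}). For almost every $x$, the vertical section of $\partial^*W$ is the boundary of the section of $W$, and $\nu_y$ is nonzero there and gives the orientation. By the area formula, the set of $x$ whose section contains a point with $\nu_y<0$ has measure at most $\hd(\{\nu_y<0\})\le CR$. For almost every other $x$, the section of $W$ is the half-line $(-\infty,\zeta(x))$.

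Hence $\partial^*W$ coincides with the graph of $\gamma$ above a Borel set whose complement has measure at most $CR$. By \eqref{a1}, the symmetric difference of $\partial^*W$ and this graph has area at most $CR$. This bounds both $\hd(\partial^*W\cap\Omega_\gamma)$ and the perimeter of $\Omega\sd\Omega_\gamma$. The isoperimetric inequality gives the last estimate.
\end{proof}

The second lemma is a scalar relative of the extension results in \cite{CCS}. Its proof uses the Poincar\'e inequality of De Giorgi, Carriero and Leaci \cite{DCL} in an elementary form.

\begin{lemma}\label{lemma:holes}
There are absolute constants $a_0,C>0$ with the following property. Let $F\subset S$ satisfy $|F|+\operatorname{Per}(F;S)^{3/2}\le a\le a_0$, and let $z$ be Lipschitz in $S$. Then there are a set $\omega\subset S$ with $|\omega|\le Ca$ and a Lipschitz function $v$ on $S$ such that $v-z$ is bounded, $v=z$ in $S\setminus\omega$, and
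\[
\|\nabla v\|_{L^2(S)}\le C\|\nabla z\|_{L^2(S\setminus F)} .
\]
\end{lemma}

\begin{proof}
Extend $F$ and $z$ to $\R^3$ by repeated even reflections in $y$. Fix a small absolute constant $\epsilon>0$. Call an open ball $B$ of radius $r\le1$ \emph{bad} if
\[
|F\cap B|>\epsilon r^3\qquad\text{or}\qquad\operatorname{Per}(F;B)>\epsilon r^2 .
\]
Let $O$ be the union of the bad balls and $\omega:=O\cap S$. The open set $O$ contains almost all of $F$. Vitali's covering lemma and the inequality $\sum r_i^3\le(\sum r_i^2)^{3/2}$ give $|\omega|\le Ca$.

Take a Whitney decomposition of $O$ into cubes $T_j$ of side $l_j$, and an associated partition of unity $\rho_j$ with $|\nabla\rho_j|\le C/l_j$. For $a_0$ small all the cubes are small. Let $B_j$ be the ball concentric with $T_j$ of radius $5\operatorname{diam}T_j$. It contains all cubes that touch $T_j$. It also meets $\R^3\setminus O$, so it is not bad.

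Let $t_j$ be a median of $z$ in $T_j$. We claim that, if $T_i$ touches $T_j$, then
\begin{equation}\label{a2}
|t_i-t_j|\le Cl_j^{-2}\int_{B_j\setminus F}|\nabla z| .
\end{equation}
Suppose for instance that $t:=t_j-t_i>0$, and consider $\min\{(z-t_i)_+,t\}\chi_{\R^3\setminus F}$. This function vanishes on half of $T_i$. For $\epsilon$ small it equals $t$ on a quarter of $T_j$. The Poincar\'e inequality in $BV(B_j)$ gives
\[
t\,l_j^2\le C\int_{B_j\setminus F}|\nabla z|+Ct\operatorname{Per}(F;B_j).
\]
For $\epsilon$ small the last term can be absorbed, which proves \eqref{a2}.

Define $v:=\sum_j t_j\rho_j$ in $O$ and $v:=z$ elsewhere. In $T_j$ we have $|v-z|\le Cl_j\operatorname{Lip}z$ and $|\nabla v|\le C\operatorname{Lip}z$. So $v$ is Lipschitz, $v-z$ is bounded, and $\nabla v=\nabla z$ almost everywhere outside $O$. In $T_j$ we also have $\nabla v=\sum_i(t_i-t_j)\nabla\rho_i$. By \eqref{a2},
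\[
|\nabla v|\le C\,\mathsf M\bigl(|\nabla z|\chi_{\{|y|<3\}\setminus F}\bigr)\qquad\text{in }\omega .
\]
The conclusion follows from the boundedness of $\mathsf M$ in $L^2$.
\end{proof}

\end{document}
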